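\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\newenvironment{pf}{\par\noindent\emph{Proof.}\;}{\hfill$\square$\par\medskip}
\newenvironment{pf*}[1]{\par\noindent\emph{#1.}\;}{\hfill$\square$\par\medskip}

\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\qp}{\bQ_p}
\newcommand{\zp}{\bZ_p}
\newcommand{\gH}{\mathbf H}
\newcommand{\gT}{\mathbf T}
\newcommand{\gU}{\mathbf U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\vare}{\varepsilon}
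\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{The Bloch-Kato conjecture to leading order \\ for the powers of a variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a $p$-adic cohomology group of a smooth projective variety over a number field.
We prove that the Selmer group of $V^{\otimes n}(j)$ has the dimension predicted by Bloch and Kato up to an error $o(\dim V^{\otimes n})$, provided that the weight is large in absolute value compared with $\sqrt n$.
We prove Jannsen's conjecture on $H^2$ to the same precision for tensor and symmetric powers, in all weights outside a finite set which contains no even integer $\leqq -4$.
Nothing is assumed about the variety, the field or the prime.
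Both results come from a comparison theorem, which computes the Galois cohomology of large irreducible representations in terms of that of their central characters over a tower of number fields.
\end{abstract}

\section{Introduction}\label{sect1}
Let $X$ be a smooth projective variety over a number field $K$, and let $p$ be a prime number.
We fix an integer $i \geqq 1$ and put
\[ V:=H^i(X_{\ol K},\qp), \]
which we assume to be non-zero.
Let $S$ be a finite set of places containing those above $p\cdot\infty$ and those of bad reduction, and let $G_S=\Gal(K_S/K)$ be the Galois group of the maximal extension unramified outside $S$.
We study the Galois cohomology of the K\"unneth summand $V^{\otimes n}(j)$ of $H^{ni}(X^n_{\ol K},\qp(j))$, and of $\Sym^n V(j)$, as $n$ grows.
These representations are pure of weight
\[ w=ni-2j. \]

\subsection{Selmer groups of tensor powers}
Let $W$ be one of these representations.
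The conjecture of Bloch and Kato (\cite{BK} \S5, \cite{FP}) identifies $\dim H^1_f(K,W)$, for $w \ne 0$, with the order of $L(W^*(1),s)$ at $s=0$.
For $w \geqq 1$ this order is zero, and for $w \leqq -3$ it is dictated by the expected functional equation.
Put
\[ t(W):=\sum_{v | p} \dim_{\qp} D_{\rm dR}(K_v,W)/{\rm Fil}^0 . \]
In these two ranges the conjecture says that $\dim H^1_f(K,W)$ equals
\[ r(W):=\begin{cases}
 0 & (w \geqq 1), \\
 t(W)-\sum_{v | \infty} \dim H^0(K_v,W) \quad & (w \leqq -3).
\end{cases} \]
Our first result is that this holds to leading order.

\begin{thm}[\S\ref{sect5}]\label{thm1}
Let $(j_n)_{n \geqq 1}$ be integers such that the weights $w_n=ni-2j_n$ satisfy $|w_n|/\sqrt n \to \infty$. Then
\[ \dim H^1_f(K,V^{\otimes n}(j_n)) = r(V^{\otimes n}(j_n))+o(\dim V^{\otimes n}) \qquad (n \to \infty). \]
\end{thm}
The hypothesis allows almost all twists in the strip $0 \leqq j \leqq ni$, where the Hodge-Tate weights can take both signs.

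\subsection{Second cohomology groups}
Jannsen conjectured that $H^2(G_S,W)$ vanishes if $w \geqq 0$ or $j>ni+1$, and asked whether, away from the central weight, it is accounted for by local cohomology (\cite{J} Conjecture 1, Question 2).
Theorem \ref{thm1} is deduced from the following estimate, in which the weight may stay bounded.
We write $T^n$ for either $V^{\otimes n}$ or $\Sym^n V$.

\begin{thm}[\S\ref{sect4}]\label{thm2}
There is a finite set $\Sigma \subset \bZ$, containing no even integer $\leqq -4$, such that
\[ \lim_{n \to \infty} \ \sup_{j \,:\, ni-2j \notin \Sigma} \ \frac{\dim H^2(G_S,T^n(j))}{\dim T^n}=0 . \]
\end{thm}
If $i$ is even, the theorem thus applies in every weight $\leqq -3$ that occurs.
In positive weights it is a statement of Leopoldt type, as one sees from its dual form.

\begin{cor}[\S\ref{sect5}]\label{cor1}
The kernel of the localization map
\[ H^1_f(K,T^n(j)) \lra \bigoplus_{v | p} \ H^1(K_v,T^n(j)) \]
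has dimension $o(\dim T^n)$, uniformly for the $j$ with $w \ne 0$ and $-w-2 \notin \Sigma$.
\end{cor}

\subsection{Reduction to characters}\label{sect1-3}
The comparison theorem behind these results does not involve a variety.
Let $\gH$ be a simply connected semisimple group of dimension $d$ over $\qp$, and let $H \subset \gH(\qp)$ be an open uniform pro-$p$ subgroup.
Put $H_a:=H^{p^a}$, which is normal of index $p^{ad}$.
For a dominant weight $\lam$, let $W_\lam$ be the irreducible representation of $\gH$ of highest weight $\lam$, and put
\begin{equation}\label{eq-m}
 m(\lam):=\min_{\gH'} \ \max_{\alpha} \ \langle \lam,\alpha^\vee \rangle .
\end{equation}
Here $\gH'$ runs through the $\qp$-simple factors of $\gH$, and $\alpha$ through the absolute simple roots of $\gH'$.
If $\gH$ is trivial we put $m(0):=\infty$.

Assume that $\mu_{2p} \subset K$, and that we are given a Galois extension $L/K$ with
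\[ K(\mu_{p^\infty}) \subset L \subset K_S, \qquad \Gal(L/K)=Z \times H, \qquad Z \cong \zp^c . \]
The cyclotomic character $\kappa$ is trivial on $H$, because $H^{\rm ab}$ is finite and $1+2p\zp$ is torsion-free.
We regard it as a character of $Z$.
Let $K_a$ be the number field fixed by $Z \times H_a$.

\begin{thm}[\S\ref{sect3}]\label{thm3}
For every continuous character $\omega : Z \to \ol\bQ{}_p^\times$, the limit
\[ \delta(\omega):=\lim_{a \to \infty} \frac{\dim H^2(\Gal(K_S/K_a),\omega)}{[K_a:K]} \]
exists and is an integer. Moreover{\rm:}
\begin{enumerate}
\item[{\rm(1)}]
There is a constant $C$ such that for all $\omega$ and all $\lam$ with $m(\lam) \geqq 1$,
\[ \left| \frac{\dim H^2(G_S,W_\lam \otimes \omega)}{\dim W_\lam}-\delta(\omega) \right| \leqq C\, m(\lam)^{-1/(d+1)} . \]
\item[{\rm(2)}]
There is an ideal $\fa \subset \zp[[Z]]$ such that $\delta(\omega)>0$ if and only if $\omega(\fa)=0$.
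\item[{\rm(3)}]
We have $\delta(\kappa^j)=0$ for every $j \geqq 2$, and $\delta(1) \leqq [K:\bQ]/4$.
\end{enumerate}
\end{thm}
To leading order, the cohomology of a large representation therefore depends only on its central character.
Any theorem on $\qp(j)$ valid over all number fields passes to large representations with central character $\kappa^j$.
In (3) we use the theorems of Soul\'e and of Waldschmidt in this way.
Likewise, the conjectures of Leopoldt and Schneider \cite{Sc} for the fields $K_a$ would give $\delta(\kappa^j)=0$ for all $j \leqq 0$.

The idea of the proof is to choose a good lattice.
Over a suitable finite extension of $\qp$, the group $H$ has a free orbit on a flag variety.
We take the lattice of those elements of $W_\lam$ which, viewed as sections, are integral near this orbit.
Its reduction turns out to be, up to a small quotient, an iterated extension of the regular representation of $H/H_a$ with $a$ large (Proposition \ref{prop-lattice}).

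\begin{exmp}
{\rm
Let $X$ be an elliptic curve without potential complex multiplication over any number field, and let $i=1$.
By Serre's open image theorem, Theorem \ref{thm3} applies after a finite extension of $K$, with $\gH={\rm SL}_2$ and with $Z$ a group of scalars.
The central character of $\Sym^n V(j)$ depends only on $w=n-2j$, and we obtain
\[ \dim H^2(G_S,\Sym^n V(j))=O(n^{3/4}) \]
uniformly for $w$ outside a finite set. This includes all even $w \leqq -4$.
}
\end{exmp}

Exact vanishing theorems for such groups have been obtained for special motives, notably by Euler systems \cite{Ka} and by automorphy lifting \cite{NT}.
The idea of bounding $H^2$ for many representations at once through a single Iwasawa module is due to Coates and Kim \cite{CK}, for CM Jacobians.
Martin \cite{Mt} combines it with $p$-adic equidistribution of characters, as we do in \S\ref{sect4}.
The closest earlier work is that of Zehavi \cite{Z}, who uses non-commutative Iwasawa theory to bound $H^2$ over $\bQ$ for algebraic representations of ${\rm GSp}_{2g}$, and deduces Kim's dimension inequality for curves.
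Theorem \ref{thm3} treats arbitrary fields and semisimple groups, and identifies the limit for every central character. It is this identification that removes the exceptional even weights.
On the algebraic side, the growth of Iwasawa modules along a tower is due to Harris \cite{Ha}.
Their growth in the highest weight was studied for products of ${\rm SL}_2$ by Marshall \cite{Ma}, whose strategy of reducing modulo $p$ we follow, and by Fu \cite{Fu}; see also \cite{GS}.
The interpolation argument in Lemma \ref{lem-peak} is in the spirit of Amice \cite{A}.

We do not prove the conjectures of Bloch-Kato and Jannsen themselves, which assert that the error terms vanish.
Nor do we determine the leading term of $\dim H^1_f$ when $w=O(\sqrt n)$, or the set $\Sigma$.

\subsection*{Organization of this paper}
The lattices are constructed in \S\ref{sect2}.
In \S\ref{sect3} we apply them to Iwasawa modules, uniformly in the central character, and obtain Theorem \ref{thm3}.
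In \S\ref{sect4} we show that almost all constituents of $T^n(j)$ have $m(\lam)$ large and $\delta(\omega)=0$.
The passage to Selmer groups is made in \S\ref{sect5} by global duality.

\subsection{Notation}
The letter $E$ denotes a finite extension of $\qp$ with integer ring $O$, uniformizer $\varpi$ and residue field $\bF$, and $|\cdot|$ is the absolute value with $|p|=p^{-1}$.
Representations are taken over a sufficiently large $E$, and dimensions are dimensions over $E$.
Group cohomology is continuous cohomology.

Let $g_1,\dotsc,g_d$ be a minimal set of topological generators of $H$.
For $\gamma \in \bN^d$ put $b^\gamma:=(g_1-1)^{\gamma_1}\dotsb(g_d-1)^{\gamma_d}$ and $|\gamma|:=\sum \gamma_l$.
We use the following facts from \cite{DDMS} Chapter 7.
The ring $O[[H]]$ is a left and right noetherian domain, and each of its elements is uniquely a series $\sum c_\gamma b^\gamma$ with $c_\gamma \in O$.
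The graded ring of $\bF[[H]]$ for its maximal ideal is the polynomial ring $\bF[X_1,\dotsc,X_d]$, where $X_l$ is the class of $g_l-1$.
For $f=\sum c_\gamma b^\gamma \ne 0$ we put
\[ \nu(f):=\min\big\{\,|\gamma| \ \big| \ |c_\gamma|=\max{}_{\gamma'} |c_{\gamma'}| \,\big\}. \]

\section{Lattices in irreducible representations}\label{sect2}
Let $\gH$ and $H$ be as in \S\ref{sect1-3}, and assume $d>0$.
We fix a finite Galois extension $E_0/\qp$ which splits $\gH$, and opposite Borel subgroups $\gT\gU$ and $\gT\gU^-$ over $E_0$.
Let $A$ be the ring of regular functions on $\gH_{E_0}$ which are invariant under right translation by $\gU$.
The group $\gH$ acts on it by $(hs)(g):=s(h^{-1}g)$, and the eigenspaces of right translation by $\gT$ give a decomposition
\[ A=\bigoplus_{\lam \ \text{dominant}} A_\lam, \qquad A_\lam \cong W_\lam, \qquad A_\lam A_{\lam'} \subset A_{\lam+\lam'} . \]

We call a weight $\mu$ {\it basic} if it is a sum of fundamental weights, exactly one from each $\qp$-simple factor of $\gH$.
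There are finitely many basic weights.
By \eqref{eq-m}, for every dominant $\lam$ there is a basic $\mu$ such that $\lam-m(\lam)\mu$ is dominant.

\subsection{A free orbit}
Fix a basic weight $\mu$.
For $g \in \gH(E)$ with $E \supset E_0$, let $e_g \in A_\mu^* \otimes E$ be evaluation at $g$.
It is non-zero, and $he_g=e_{hg}$.

\begin{lem}\label{lem-free}
There are a finite extension $E/E_0$ and a point $x \in \gH(E)$ such that the line $Ee_x$ is preserved by no element $h \ne 1$ of $H$, and by no non-zero element of the $\qp$-Lie algebra $\fh$ of $H$.
\end{lem}
\begin{pf}
Since $\gU^-\gT\gU$ is dense, restriction to $\gU^- \cong \mathbb A^u$ embeds $A_{2\mu}$ into the polynomials over $E_0$ of degree $<D$ in each variable, for some $D$.
Let $\xi$ be algebraic of degree $\geqq D^u$ over $E_0$, and let $x \in \gU^-(E_0(\xi))$ have coordinates $(\xi,\xi^D,\dotsc,\xi^{D^{u-1}})$.
Then no non-zero element of $A_{2\mu}$ vanishes at $x$.

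Let $\phi$ be an $E_0$-linear endomorphism of $A_\mu^*$ having $e_x$ as an eigenvector.
The coordinates of $g \mapsto \phi(e_g) \wedge e_g$ belong to $A_{2\mu}$ and vanish at $x$, so they are zero.
Hence every $e_g$ is an eigenvector of $\phi$.
The $e_g$ form an irreducible set which spans $A_\mu^*$, so $\phi$ is a scalar.

Now suppose that $h \in H$ acts on $A_\mu^*$ as a scalar.
Then its component is central in each absolutely simple factor on which $\mu$ is non-zero.
Since $h$ is $\qp$-rational and $\mu$ is basic, Galois conjugation shows that $h$ is central.
Thus $h=1$, as $H$ is torsion-free.
The same argument applies to $\fh$.
\end{pf}

Choose an $H$-stable $O$-lattice in $A_\mu^* \otimes E$ in which $e_x$ is primitive.
It defines norms on $A_\mu^* \otimes E$ and on its exterior square.
For vectors $v,v'$ of norm $1$ we put
\[ \dist(v,v'):=\|v \wedge v'\|, \]
which is an $H$-invariant ultrametric on the projective space.
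By Lemma \ref{lem-free}, the $\qp$-analytic map $h \mapsto he_x \wedge e_x$ vanishes only at $h=1$, and its differential there is injective.
Hence there is an integer $c_0 \geqq 1$ such that
\begin{equation}\label{eq-lip}
 p^{-a-c_0} \leqq \dist(he_x,e_x) \leqq p^{-a+c_0} \qquad (a \geqq 0, \ h \in H_a \smallsetminus H_{a+1}).
\end{equation}

\subsection{Nearly induced reductions}
Fix $a \geqq 0$, and put
\[ \vare:=p^{-a-c_0}, \qquad J:=\{\,h \in H \mid \dist(he_x,e_x) \leqq \vare\,\}. \]
This is a subgroup, and $H_{a+2c_0} \subset J \subset H_a$ by \eqref{eq-lip}.
Let $h_0=1,h_1,\dotsc,h_k$ represent $H/J$, so that
\begin{equation}\label{eq-k}
 k < p^{(a+2c_0)d}.
\end{equation}
The vectors $v_t:=h_te_x$ are at mutual distance $>\vare$.
Choose a compact open neighborhood $\Omega'$ of $x$ in $\gH(E)$ on which $\|e_g-e_x\| \leqq \vare$, and put
\[ \Omega_t:=h_tJ\Omega', \qquad \Omega:=H\Omega'=\Omega_0 \cup \dotsb \cup \Omega_k . \]
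For $g \in \Omega_t$ we have $\|e_g\|=1$ and $\dist(e_g,v_t) \leqq \vare$.
So the $\Omega_t$ are disjoint, and $H$ permutes them as it permutes $H/J$.

\begin{lem}\label{lem-peak}
There is an element $\sigma \in A_{k\mu} \otimes E$ with $|\sigma|=1$ on $\Omega_0$ and $|\sigma|<1$ on $\Omega \smallsetminus \Omega_0$.
\end{lem}
\begin{pf}
For $1 \leqq t \leqq k$, choose a linear form $\beta_t$ of norm $1$ on the exterior square with $|\beta_t(v_0 \wedge v_t)|=\dist(v_0,v_t)$.
The function $\ell_t(g):=\beta_t(e_g \wedge v_t)$ belongs to $A_\mu \otimes E$.
It satisfies $|\ell_t(g)| \leqq \dist(e_g,v_t)$ on $\Omega$.
On $\Omega_0$ it satisfies $|\ell_t(g)|=\dist(v_0,v_t)$, because there $e_g$ differs from a unit multiple of $v_0$ by a vector of norm $\leqq \vare$.

Since $H$ permutes the balls of radius $\vare$ around the $v_t$ transitively and isometrically, the number
\[ P:=\prod_{t' \ne t} \dist(v_t,v_{t'}) \]
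does not depend on $t \in \{0,\dotsc,k\}$.
The product $\ell_1 \dotsb \ell_k$ has absolute value $P$ on $\Omega_0$.
On $\Omega_t$ with $t \geqq 1$, its absolute value is at most
\[ \vare \prod_{t' \ne 0,t} \dist(v_t,v_{t'})=\frac{\vare}{\dist(v_t,v_0)}\,P<P . \]
A scalar multiple of $\ell_1 \dotsb \ell_k$ therefore has the required property.
\end{pf}

\begin{prop}\label{prop-lattice}
There are a finite extension $E/\qp$ and a constant $C_0$, depending only on $H$, with the following property.
For any $a \geqq 0$ and any $\lam$ with $m(\lam) \geqq 1$, there are an $H$-stable $O$-lattice $L_\lam \subset W_\lam$ and an $H$-submodule $I \subset L_\lam/\varpi L_\lam$ such that $I$ is an iterated extension of copies of $\bF[H/H_a]$ and
\[ \dim W_\lam-\dim_{\bF} I \leqq \frac{C_0\, p^{ad}}{m(\lam)} \, \dim W_\lam . \]
\end{prop}
\begin{pf}
We may use the same $E$ and $c_0$ for all basic weights.
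Put $m:=m(\lam)$, choose a basic $\mu$ with $\lam-m\mu$ dominant, and let $J$, $k$, $\Omega$, $\sigma$ be as above.
The compact set $\Omega$ is Zariski dense in $\gH_E$. So for every dominant $\lam'$,
\[ L_{\lam'}:=\{\,s \in A_{\lam'} \otimes E \mid s(\Omega) \subset O\,\} \]
is an $H$-stable lattice.
Its reduction $\ol L_{\lam'}$ is a space of $\bF$-valued functions on $\Omega$.

Let $I_t \subset \ol L_\lam$ be the subspace of functions supported on $\Omega_t$, and put $I:=\bigoplus_t I_t$.
This module is induced from $J$, hence from $H_a$.
A finite-dimensional $\bF$-representation of the pro-$p$ group $H_a$ is an iterated extension of trivial ones. Thus $I$ is an iterated extension of copies of $\bF[H/H_a]$.

We claim that $\dim_{\bF} I \geqq (1-dk/m)\dim W_\lam$, which suffices by \eqref{eq-k}.
We may assume $k \leqq m$.
By Lemma \ref{lem-peak}, the reduction $\ol\sigma_t$ of $h_t\sigma \in L_{k\mu}$ is nowhere zero on $\Omega_t$ and vanishes on the rest of $\Omega$.
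Hence the map
\[ \ol L_{\lam-k\mu} \lra I, \qquad s \longmapsto (\ol\sigma_t\, s)_{0 \leqq t \leqq k} \]
is injective.
Let $\rho$ be half the sum of the positive roots.
For each positive root $\beta$ we have $\langle \lam+\rho,\beta^\vee \rangle \geqq m \langle \mu,\beta^\vee \rangle$, and Weyl's formula gives
\[ \frac{\dim W_{\lam-k\mu}}{\dim W_\lam}
 =\prod_{\beta>0} \left(1-\frac{k\langle \mu,\beta^\vee \rangle}{\langle \lam+\rho,\beta^\vee \rangle}\right)
 \geqq \left(1-\frac km \right)^{d} \geqq 1-\frac{dk}{m} . \]
This proves the claim.
\end{pf}

\subsection{Cokernels}

\begin{cor}\label{cor-coker}
There is a constant $C_1$, depending only on $H$, such that for every finite extension $E/E_0$ and every non-zero $f \in O[[H]]$ we have
\[ \frac{\dim W/fW}{\dim W} \leqq
\begin{cases}
 \nu(f)\, p^{-a} & (W=E[H/H_a]), \\
 C_1(1+\nu(f))\, m(\lam)^{-1/(d+1)} \quad & (W=W_\lam, \ m(\lam) \geqq 1).
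\end{cases} \]
\end{cor}
\begin{pf}
We may enlarge $E$, and scale $f$ so that its reduction $\ol f$ is non-zero.
For any stable lattice $L \subset W$ with reduction $\ol L$, we have $\dim W/fW \leqq \dim_{\bF} \ol L/\ol f\,\ol L$.

The leading form $F \in \bF[X_1,\dotsc,X_d]$ of $\ol f$ has degree $\nu(f)$.
Since $(g_l-1)^{p^a}=0$ in $\bF[H/H_a]$, the graded module of $\bF[H/H_a]/\ol f\,\bF[H/H_a]$ is a quotient of
\[ \bF[X_1,\dotsc,X_d]/(X_1^{p^a},\dotsc,X_d^{p^a},F). \]
Let $X^\gamma$ be the largest monomial of $F$ in the lexicographic order.
The last ring is spanned by the monomials with all exponents $<p^a$ which are not divisible by $X^\gamma$.
There are at most $|\gamma|\,p^{a(d-1)}=\nu(f)\,p^{a(d-1)}$ of these. This proves the first case.

The dimension of the cokernel of $\ol f$ is subadditive in extensions.
So the bound just obtained and Proposition \ref{prop-lattice} give
\[ \frac{\dim W_\lam/fW_\lam}{\dim W_\lam} \leqq \nu(f)\,p^{-a}+\frac{C_0\,p^{ad}}{m(\lam)} \]
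for every $a$.
Choose $a$ with $p^a \leqq m(\lam)^{1/(d+1)}<p^{a+1}$.
\end{pf}

\section{Comparison with central characters}\label{sect3}
The setting is that of \S\ref{sect1-3}. We put
\[ R:=\zp[[Z]], \qquad \Lam:=\zp[[Z \times H]]=R[[H]]. \]
Both rings are noetherian.
We identify a character $\omega$ of $Z$ with the homomorphism $R \to O$ that it induces, and write $f(\omega) \in O[[H]]$ for the image of $f \in \Lam$.

\subsection{A uniform estimate}

\begin{prop}\label{prop-uniform}
Let $M$ be a finitely generated right $\Lam$-module.
There are a constant $C$, and an integer $\delta_M(\omega)$ for each character $\omega$, such that
\begin{align}
\label{eq-level}
 \left| \frac{\dim M \otimes_\Lam (E[H/H_a] \otimes \omega)}{p^{ad}}-\delta_M(\omega) \right| & \leqq C p^{-a}, \\
\label{eq-weight}
 \left| \frac{\dim M \otimes_\Lam (W_\lam \otimes \omega)}{\dim W_\lam}-\delta_M(\omega) \right| & \leqq C\, m(\lam)^{-1/(d+1)}
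\end{align}
for all $\omega$, all $a \geqq 0$ and all $\lam$ with $m(\lam) \geqq 1$.
\end{prop}
\begin{pf}
If $d=0$, take $\delta_M(\omega):=\dim M \otimes_\Lam \omega$. Assume $d>0$.
Call an ideal of $R$ {\it good} if the assertion holds, with some constant, for the characters which kill it.
Suppose that the zero ideal is not good, and let $\fp$ be maximal among the ideals which are not good.
A character killing $\fp$ kills one of the finitely many minimal primes over $\fp$, so $\fp$ is prime.
We have $p \notin \fp$, since no character kills $p$.

Put $R':=R/\fp$ and $\Lam':=\Lam/\fp\Lam$.
The elements of $\Lam'$ are the series $\sum c_\gamma b^\gamma$ with $c_\gamma \in R'$.
The domain $R'$ is finite over a power series ring over $\zp$, so each of its non-zero elements is non-zero at some character.
Given non-zero $f,f' \in \Lam'$, we can therefore find $\omega$ with $f(\omega) \ne 0$ and $f'(\omega) \ne 0$.
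Since $O[[H]]$ is a domain, $ff' \ne 0$. Thus $\Lam'$ is a left and right noetherian domain.

Let $\delta$ be the rank of $M':=M/M\fp$ over $\Lam'$.
The torsion-free quotient of $M'$ embeds into $\Lam'^{\,\delta}$, and so there are exact sequences
\[ \Lam'^{\,\delta} \lra M' \lra N_1 \lra 0, \qquad M' \lra \Lam'^{\,\delta} \lra N_2 \lra 0 \]
with $N_1$ and $N_2$ finitely generated and torsion.
Write $N_1 \oplus N_2$ as a quotient of $\bigoplus_{l=1}^s \Lam'/f_l\Lam'$ with all $f_l \ne 0$.
For any $\omega$ killing $\fp$ and any finite-dimensional representation $W$ of $H$, right exactness of the tensor product gives
\begin{equation}\label{eq-error}
 \big| \dim M \otimes_\Lam (W \otimes \omega)-\delta \dim W \big| \leqq \sum_{l=1}^s \ \dim W/f_l(\omega)W .
\end{equation}

Let $\mathfrak c_l \ne 0$ be the ideal of $R'$ generated by the coefficients of $f_l$.
There is an integer $\nu_0$ such that each $\mathfrak c_l$ is generated by the coefficients with $|\gamma| \leqq \nu_0$.
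If $\omega(\mathfrak c_l) \ne 0$, then $f_l(\omega) \ne 0$ and $\nu(f_l(\omega)) \leqq \nu_0$.
By \eqref{eq-error} and Corollary \ref{cor-coker}, the assertion holds with $\delta_M(\omega)=\delta$ and a single constant for all $\omega$ which kill $\fp$ and none of the $\mathfrak c_l$.
The inverse images of the $\mathfrak c_l$ in $R$ are good, by the maximality of $\fp$.
Hence $\fp$ is good, a contradiction.
\end{pf}

\subsection{Proof of Theorem \ref{thm3}}\label{sect3-2}
The field $K$ is totally imaginary.
Hence $G_S$ has $p$-cohomological dimension $\leqq 2$, and its cohomology with finite $p$-primary coefficients is finite (\cite{NSW} \S8.3).
It follows that $H^2(G_S,-)$ is a right exact functor on finitely generated left $\Lam$-modules, on which $G_S$ acts through $Z \times H$.
Put
\[ M:=H^2(G_S,\Lam), \]
a compact right $\Lam$-module.
Using a finite presentation, we get $H^2(G_S,N)=M \otimes_\Lam N$ for every finitely generated $N$.
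The case $N=\bF_p$ and Nakayama's lemma show that $M$ is finitely generated, say by $n_0$ elements.
Taking for $N$ a stable lattice, we obtain
\begin{equation}\label{eq-H2}
 H^2(G_S,W)=M \otimes_\Lam W, \qquad \dim H^2(G_S,W) \leqq n_0 \dim W
\end{equation}
for every finite-dimensional representation $W$ of $Z \times H$.

By Shapiro's lemma, $H^2(G_S,E[H/H_a] \otimes \omega)=H^2(\Gal(K_S/K_a),\omega)$.
So \eqref{eq-level} shows that $\delta(\omega)$ exists and equals $\delta_M(\omega)$, and \eqref{eq-weight} is the assertion (1).

To prove (2), fix $a$ with $Cp^{-a}<1/2$.
Then $M_a:=M \otimes_\Lam R[H/H_a]$ is a finitely generated $R$-module, and by \eqref{eq-level}
\[ \delta(\omega)>0 \quad \Longleftrightarrow \quad \dim M_a \otimes_R \omega>p^{ad}/2 . \]
The condition on the right is the vanishing at $\omega$ of a Fitting ideal of $M_a$.

Finally, let $F$ be a number field.
By Soul\'e \cite{So} Th\'eor\`eme 5 (see also \cite{We} VI.8, which covers $p=2$ for totally imaginary $F$), we have $H^2(\Gal(F_S/F),\qp(j))=0$ for $j \geqq 2$.
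The dimension of $H^2(\Gal(F_S/F),\qp)$ is the Leopoldt defect of $F$ (\cite{NSW} \S10.3), which is at most half the unit rank by Waldschmidt \cite{Wa}.
Applying these two facts to the totally imaginary fields $K_a$, we obtain (3). \hfill$\square$

\section{Tensor and symmetric powers}\label{sect4}
We return to $V=H^i(X_{\ol K},\qp)$ over an arbitrary number field $K$, and prove Theorem \ref{thm2}.

\subsection{Reductions}\label{sect4-1}
The dimension of $H^2$ is subadditive in extensions, and does not decrease when $G_S$ is replaced by an open subgroup.
We may therefore replace $V$ by its semisimplification, and $K$ by a finite extension inside $K_S$.

The image $G$ of $G_S$ in ${\rm GL}(V \oplus \qp(1))$ is a compact $p$-adic Lie group whose Lie algebra acts faithfully and semisimply.
This Lie algebra is thus a product $\fz \times \fh$, with $\fh$ semisimple and $\fz$ abelian acting by semisimple endomorphisms.
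The action of $\fh$ integrates to an algebraic representation, with finite kernel, of the simply connected group $\gH$ with Lie algebra $\fh$.
After enlarging $K$, we have $G=Z \times H$ as in \S\ref{sect1-3}.

Choose a basis $y_1,\dotsc,y_N$ of $V \otimes E$ consisting of eigenvectors for $Z$ and for a split maximal torus $\gT$ of $\gH_E$.
Let $\chi_t$ and $\tau_t$ be the characters of $Z$ and of $\gT$ on $y_t$.
Shrinking $Z$, we may assume that $\kappa$ and all $\chi_t$ are congruent to $1$ modulo $2p^2$.
Then $\kappa^{1/2}:=\exp(\frac12\log \kappa)$ is defined, and we put
\[ \psi_t:=\chi_t\,\kappa^{i/2}. \]
The $\psi_t$ generate a free abelian group. We choose a basis $\xi_1,\dotsc,\xi_e$ of it, and identify it with $\bZ^e$.
By Poincar\'e duality and the hard Lefschetz theorem, $V^* \cong V(i)$.
Hence the set $\{\psi_1,\dotsc,\psi_N\}$ is stable under inversion, and
\begin{equation}\label{eq-diff}
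 \text{the differences $\psi_t-\psi_{t'}$ generate a subgroup of $\bZ^e$ containing $2\bZ^e$.}
\end{equation}

For $(u,z) \in \zp \times \zp^e$, define a character of $Z$ by
\[ \omega_{u,z}:=\kappa^{-u/2}\,\xi_1^{z_1} \dotsb \xi_e^{z_e}. \]
Its value at an element of $Z$ is the exponential of a linear form in $(u,z)$ with coefficients in $p^2O$.
So for each $\theta \in R$, the function $\theta(u,z):=\omega_{u,z}(\theta)$ belongs to the Tate algebra $E\langle u,z \rangle$.
Let $\fa$ be the ideal of Theorem \ref{thm3}\,(2), and put
\[ \Sigma:=\{\,w \in \bZ \mid \theta(w,z)=0 \ \text{ for all $\theta \in \fa$ and $z \in \zp^e$}\,\}. \]

\begin{lem}\label{lem-Sigma}
The set $\Sigma$ is finite, and contains no even integer $\leqq -4$.
\end{lem}
\begin{pf}
We have $\omega_{-2j,0}=\kappa^j$, so the second assertion follows from Theorem \ref{thm3}\,(3).
In particular $\theta(-4,0) \ne 0$ for some $\theta \in \fa$.
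By Strassmann's theorem $\theta(u,0)$ has finitely many zeros in $\zp$, and these include $\Sigma$.
\end{pf}

\begin{lem}\label{lem-thin}
For every $\epsilon>0$ there is an integer $a$ such that, for every integer $w \notin \Sigma$, the set
\[ B_w:=\{\,z \in \zp^e \mid \delta(\omega_{w,z})>0\,\} \]
meets at most $\epsilon\, p^{ae}$ residue classes modulo $p^a$.
\end{lem}
\begin{pf}
The zero set in $\zp^e$ of a non-zero element of $E\langle z \rangle$ is compact of Haar measure zero, by the theorems of Strassmann and Fubini.
It is therefore contained in an open and closed set of measure $<\epsilon$.
This proves the lemma for any finite set of integers $w \notin \Sigma$.

Choose $\theta \in \fa$ with $\theta(u,z) \ne 0$.
Its coefficients with respect to $z$ generate an ideal of $E\langle u \rangle$, and this ideal is generated by a polynomial $Q(u) \ne 0$.
Write $\theta=Q\,\theta_1$.
Then $\theta_1(u_0,z)$ is a non-zero series for every $u_0 \in \zp$.
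Its zero set lies in an open and closed set $Y$ of measure $<\epsilon$.
By compactness of $\zp^e \smallsetminus Y$, the same $Y$ contains the zero set of $\theta_1(u,z)$ for all $u$ near $u_0$.
Since $\zp$ is compact, finitely many sets $Y$ suffice for all $u$.
This deals with all $w$ such that $Q(w) \ne 0$, and only finitely many others remain.
\end{pf}

\subsection{Distribution of the constituents}
The space $T^n \otimes E$ has a basis of monomials in $y_1,\dotsc,y_N$, which are non-commutative or commutative according as $T^n=V^{\otimes n}$ or $\Sym^n V$.
Choose one of them uniformly at random, and let $n_t$ be the number of occurrences of $y_t$ in it.
Put $\mathbf n:=(n_1,\dotsc,n_N)$.

\begin{lem}\label{lem-equi}
Fix $q \geqq 1$. As $n \to \infty$, the vector $\mathbf n$ modulo $q$ becomes uniformly distributed on the elements of $(\bZ/q\bZ)^N$ with coordinate sum $n$.
\end{lem}
\begin{pf}
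Let $\zeta_1,\dotsc,\zeta_N$ be $q$-th roots of unity, not all equal.
We have to show that the mean of $\prod \zeta_t^{n_t}$ tends to $0$.
For tensor powers this mean is $((\zeta_1+\dotsb+\zeta_N)/N)^n$.
For symmetric powers it is the coefficient of $x^n$ in $\prod_t (1-\zeta_tx)^{-1}$ divided by $\binom{n+N-1}{N-1}$.
The poles of this function have order $<N$, so the quotient is $O(1/n)$.
\end{pf}

Decompose $T^n(j) \otimes E$ into irreducible representations $W_\lam \otimes \omega$ of $\gH \times Z$.
By the {\it proportion} of a set of constituents we mean the sum of their dimensions divided by $\dim T^n$.

\begin{prop}\label{prop-most}
\begin{enumerate}
\item[{\rm(1)}]
For fixed $m_0$, the proportion of constituents with $m(\lam) \leqq m_0$ tends to $0$ as $n \to \infty$, uniformly in $j$.
\item[{\rm(2)}]
The proportion of constituents with $\delta(\omega)>0$ tends to $0$ as $n \to \infty$, uniformly for the $j$ with $ni-2j \notin \Sigma$.
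\end{enumerate}
\end{prop}
\begin{pf}
(1)\; We may assume $\gH \ne 1$.
If $m(\lam) \leqq m_0$, then for some $\qp$-simple factor $\gH'$ the component of $\lam$ on $\gH'$ lies in a finite set depending only on $m_0$.
Fix such a factor and one of its simple roots $\alpha$.
For all these $\lam$, the pairings of $\alpha^\vee$ with the weights of $W_\lam$ lie in one finite set $\Phi \subset \bZ$.
The proportion of such constituents is therefore at most the probability that
\[ \sum_t n_t \langle \tau_t,\alpha^\vee \rangle \in \Phi . \]
The integers $\langle \tau_t,\alpha^\vee \rangle$ have sum zero and are not all zero, as $\gH$ acts on $V$ with finite kernel.
So they are not all congruent modulo a large prime $q$.
By Lemma \ref{lem-equi}, the upper limit of the probability is at most $\#\Phi/q$. Let $q \to \infty$.

(2)\; The group $Z$ acts on the chosen monomial of $T^n(j) \otimes E$ by
\[ \kappa^j \prod_t \chi_t^{n_t}=\omega_{w,z}, \qquad w=ni-2j, \quad z=\sum_t n_t\psi_t \in \bZ^e . \]
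The proportion in question is the probability that $z \in B_w$, and the distribution of $z$ does not depend on $j$.
Given $\epsilon>0$, take $a$ as in Lemma \ref{lem-thin}.
By Lemma \ref{lem-equi} and \eqref{eq-diff}, for large $n$ each residue class modulo $p^a$ contains $z$ with probability at most $2^{e+1}p^{-ae}$.
Then $z \in B_w$ with probability at most $2^{e+1}\epsilon$, for every $w \notin \Sigma$.
\end{pf}

\begin{pf*}{Proof of Theorem \ref{thm2}}
We take the set $\Sigma$ of Lemma \ref{lem-Sigma}, and fix $m_0 \geqq 1$.
To the constituents with $m(\lam)>m_0$ and $\delta(\omega)=0$ we apply Theorem \ref{thm3}\,(1).
To the others we apply the inequality in \eqref{eq-H2}.
By Proposition \ref{prop-most},
\[ \limsup_{n \to \infty} \ \sup_{j \,:\, ni-2j \notin \Sigma} \ \frac{\dim H^2(G_S,T^n(j))}{\dim T^n} \leqq C\,m_0^{-1/(d+1)}. \]
Since $m_0$ is arbitrary, the theorem follows.
\end{pf*}

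\section{Comparison with Selmer groups}\label{sect5}
In this section $K$ and $V$ are the original field and representation, and $W=T^n(j)$ has weight $w$.
It is a de Rham representation, and
\[ W^*(1) \cong T^n(ni+1-j) \]
has weight $-w-2$.
By purity, $H^0(K,W)=0$ if $w \ne 0$.

\subsection{Global duality}

\begin{lem}\label{lem-PT}
Assume $w \ne 0$, and let $N_p(W)$ be the kernel of the map in Corollary \ref{cor1}. Then
\begin{align*}
 \dim N_p(W) & \leqq \dim H^2(G_S,W^*(1)), \\
 \dim H^1_f(K,W) & \leqq \dim H^2(G_S,W^*(1))+t(W).
\end{align*}
\end{lem}
\begin{pf}
Let $S_f$ be the set of finite places in $S$, and let $N_S \subset H^1(G_S,W)$ consist of the classes which vanish at all $v \in S_f$.
Since $H^0(K,W)=0$, Poitou-Tate duality (\cite{NSW} \S8.6) gives an exact sequence
\[ 0 \lra N_S^* \lra H^2(G_S,W^*(1)) \lra \bigoplus_{v \in S_f} H^0(K_v,W)^* \lra 0 . \]
On the other hand, $N_S$ is the kernel of $H^1_f(K,W) \to \bigoplus_{v \in S_f} H^1_f(K_v,W)$.
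By \cite{BK} Corollary 3.8.4 for $v|p$, and by the definition for $v \nmid p$, we have
\[ \dim H^1_f(K_v,W)-\dim H^0(K_v,W)=
\begin{cases}
 \dim_{\qp} D_{\rm dR}(K_v,W)/{\rm Fil}^0 \quad & (v | p), \\
 0 & (v \nmid p).
\end{cases} \]
Both inequalities follow.
\end{pf}

Corollary \ref{cor1} follows from the first inequality and Theorem \ref{thm2}.

\subsection{Proof of Theorem \ref{thm1}}
Let $W=V^{\otimes n}(j_n)$ and $w=w_n$. We treat the two signs of $w$ separately.

Assume first that $w>0$.
By the de Rham comparison theorem,
\[ t(W)=[K:\bQ] \cdot \dim_K \big(H^i_{\rm dR}(X/K)^{\otimes n}/{\rm Fil}^{j_n}\big). \]
Let $a_1,\dotsc,a_n$ be independent random variables, each taking the value $a \in \{0,\dotsc,i\}$ with probability $h^{a,i-a}(X)/\dim V$.
They have mean $i/2$ by Hodge symmetry.
Since $j_n=(ni-w)/2$, Hoeffding's inequality gives
\[ \frac{t(W)}{[K:\bQ]\dim W}={\rm Prob}\Big(a_1+\dotsb+a_n<\frac{ni-w}2\Big) \leqq \exp\Big(-\frac{w^2}{2ni^2}\Big). \]
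The right hand side tends to $0$ by hypothesis.
Moreover $-w-2 \notin \Sigma$ for large $n$, because $\Sigma$ is finite.
By Lemma \ref{lem-PT} and Theorem \ref{thm2}, we obtain $\dim H^1_f(K,W)=o(\dim W)$.

Assume next that $w \leqq -3$.
Then neither $W$ nor $W^*(1)$ has non-zero invariants, and the duality formula for Selmer groups (\cite{FP} II.2.2) reads
\[ \dim H^1_f(K,W)-\dim H^1_f(K,W^*(1))=t(W)-\sum_{v | \infty} \dim H^0(K_v,W)=r(W). \]
The first case applies to $W^*(1)$ and shows that $\dim H^1_f(K,W^*(1))=o(\dim W)$.
This completes the proof. \hfill$\square$

\begin{rem}
{\rm
For $w=O(\sqrt n)$, the term $t(W)$ in Lemma \ref{lem-PT} is in general comparable with $\dim W$.
By Corollary \ref{cor1}, what is missing there, outside finitely many weights, is that the global classes be nearly transversal to $\bigoplus_{v|p} H^1_f(K_v,W)$.
We do not know how to prove this.
}
\end{rem}

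\end{document}
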